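\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\bbox}{\nolinebreak\hfill$\blacksquare$\medbreak\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\def\<{\langle} \def\>{\rangle}

\title{A sharp isoperimetric inequality for\\ Lagrangian submanifolds of $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $n\geq 3$ the Lie sphere
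$\{e^{i\theta}\xi:\ \xi\in S^{n-1}\subset\R^n\}$ has the least volume in its
Hamiltonian isotopy class in $\C^n$, and that it is the only minimizer up to
holomorphic isometries. The same holds in complex hyperbolic space for every
radius, and for large Clifford tori in the complex hyperbolic plane. The proof
combines a heat kernel estimate with the $\Z_k$-equivariant Morse theory of a
discrete action functional.
\end{abstract}

\section{Introduction}

The subject of this paper is the isoperimetric problem for Lagrangian
submanifolds. A closed Lagrangian submanifold $L$ of a K\"ahler manifold is
{\em Hamiltonian stationary} if it is a critical point of the volume under
Hamiltonian deformations. It is {\em Hamiltonian stable} if moreover the second
variation is nonnegative, and {\em Hamiltonian volume minimizing} if
\[
\vol(\Phi(L))\geq\vol(L)\quad\hbox{for every Hamiltonian diffeomorphism }\Phi .
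\]
These notions are due to Y.-G. Oh \cite{O1,O2}. For a round circle in $\C$ the
last property is the classical isoperimetric inequality.

Oh showed that products of circles in $\C^n$ are Hamiltonian stable, and he
conjectured that they are minimizing. This conjecture is one of the motivations
of F. H\'elein and P. Romon \cite{HR}, who found all Hamiltonian stationary
tori in $\C^2$. H. Anciaux \cite{An} then checked the inequality on the
stationary tori in the class of the Clifford torus. By the recent work of J. Lee
and E. Yeon \cite{LY}, it would hold in that whole class if a smooth minimizer
existed. C. Viterbo \cite{V} proved a non-sharp lower bound for the volume in
all dimensions, and observed that the conjecture fails for some tori in $\C^3$.
In fact it fails for almost all product tori when $n\geq3$ \cite{IO}.

Minimizers are known in some compact ambient spaces. Examples are
$\R P^n\subset\C P^n$ (Kleiner and Oh \cite{O1}) and some other real forms
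\cite{IOS,IST}, and Y. Luo, H. Ma and J. Yin \cite{LMY} have just proposed a
proof for the Clifford torus of $\C P^2$. These arguments apply integral
geometry to intersection points which no Hamiltonian isotopy can remove. In
$\C^n$ every compact set is displaced by a translation. As far as we know, no
closed Lagrangian submanifold of $\C^n$, $n\geq3$, has been shown to be
Hamiltonian volume minimizing.

We provide one in each of these dimensions. The {\em Lie sphere}
\[
Q=\{e^{i\theta}\xi:\ \theta\in\R,\ \xi\in S^{n-1}\subset\R^n\}
\simeq (S^1\times S^{n-1})/\Z_2
\]
is the unit circle for $n=1$ and a Clifford torus for $n=2$. Its Hamiltonian
stability is due to A. Amarzaya and Y. Ohnita \cite{AO}. Our main result
(Theorem~\ref{main}) is that {\em for $n\geq3$, $Q$ is Hamiltonian volume
minimizing, and is the only minimizer in its class up to unitary maps and
translations}. Equivalently (Corollary~\ref{iso}), every $L\subset\C^n$ which is
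Lagrangian isotopic to $Q$ satisfies the sharp inequality
\begin{equation}\label{isop}
\vol(L)\ \geq\ \pi\,|S^{n-1}|\left(\frac{2a(L)}{\pi}\right)^{n/2},
\end{equation}
where $a(L)$ is the least positive symplectic area of a disc with boundary on
$L$. The same proof covers Lie spheres of all radii in complex hyperbolic space
$\C H^n$, $n\geq3$, and large Clifford tori in $\C H^2$ (see \cite{K} for the
stability of tori there). It does not cover the Clifford torus of $\C^2$; see
Remark~\ref{two}.

The proof slices $L$ by the primitive of the Liouville form and takes the cones
over the slices from a vertex $v$. This gives a loop of Lagrangian cones. For
$Q$ and $v=0$ it is the loop of planes $e^{it}\R^n$, $0\leq t\leq\pi$. Two
facts then conflict if the volume of $L$ is too small.
\begin{itemize}
\item By running a diffusion in $n$-dimensional directions, the Hamiltonian of
the loop can be replaced by an ambient Hamiltonian whose periodic orbits of
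negative action all have large Maslov index.
\item The loop of cones forces an orbit of negative action and small index.
Index estimates carry an error of order $n$, so we detect this orbit on a
$k$-fold cover of the loop, with $k$ a large prime.
\end{itemize}
The vertex is not fixed in advance: the topological argument selects it.

Several tools are borrowed. The heat kernel estimate is the computation behind
Huisken's monotonicity formula \cite{Hu}. The diffusion is modelled on the
stochastic description by Soner and Touzi \cite{ST} of the level set flow of
\cite{AS}; see also \cite{HaL} for traces of Hessians on Lagrangian planes. We
use Chaperon's generating functions \cite{Cha}, made homogeneous as in
Givental's work \cite{Gi}. Cyclic symmetry of iterated loops was used for
contact non-squeezing in \cite{Chi,FSZ}.

In section 2 we define the slices and state a purely symplectic inequality,
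Theorem~\ref{key}. Section 3 constructs the ambient Hamiltonian and section 4
the generating functions of the cones. Section 5 proves Theorem~\ref{key} by
finite dimensional topology. In section 6 we deduce the volume inequalities and
discuss equality.

\section{Slices and cones}

\subsection{The action}

Throughout, $n\geq2$ and $\sigma=|S^{n-1}|$. We write points of $\C^n$ as
$y=q-ip$ with $q,p\in\R^n$, and $\<.,.\>$ is the real scalar product. The
Liouville form is
\[
\alpha=\tfrac12\<iy,dy\>=\tfrac12(p\cdot dq-q\cdot dp),\qquad \omega=d\alpha .
\]
The Hamiltonian vector field of $K$ is $i\nabla K$, that is
$\dot q=\partial_pK$, $\dot p=-\partial_qK$. Since we move compact sets only,
we take all Hamiltonian isotopies compactly supported. For a Hamiltonian
diffeomorphism $\psi$ we let $a_\psi$ be the compactly supported function such
that $\psi^*\alpha-\alpha=da_\psi$. Then
$a_{\psi\circ\psi'}=a_\psi\circ\psi'+a_{\psi'}$.

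Let $L=\Phi(Q)$. On the cover $\R\times S^{n-1}$ we set
\[
X(\theta,\xi)=\Phi(e^{i\theta}\xi),\qquad
S(\theta,\xi)=\theta/2+a_\Phi(e^{i\theta}\xi).
\]
Then $dS=X^*\alpha$ and $S$ is proper. The deck transformation
$(\theta,\xi)\mapsto(\theta+\pi,-\xi)$ adds $\pi/2$ to $S$. Hence the
{\em slices} $\Sigma_s=X(S^{-1}(s))$ are compact and $\pi/2$-periodic in $s$.

\subsection{An inequality for the slices}

Let $s$ be a regular value of $S$. Along $S^{-1}(s)$ the form
$\alpha=\frac12\omega(X,.)$ does not vanish on $TL$, so $X$ is not tangent to
$L$. Thus $X/|X|$ immerses $S^{-1}(s)$ in the unit sphere. We denote by
$d\varsigma$ the induced volume element. For $\gamma>0$ put
\[
m(s)=\frac1\sigma\int_{S^{-1}(s)}|X|^\gamma\,d\varsigma,\qquad
I_\gamma(L)=\frac2\pi\int_0^{\pi/2}m(s)\,ds .
\]
Note that $I_\gamma(Q)=1$. The number $I_\gamma(L)$ depends on the position of
the origin, and this is why the next statement involves a family.

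\begin{theorem}\label{key}
Let $n/3\leq\gamma\leq n$ and let $B\subset\C^n$ be a closed ball centred at
$0$. Let $(\Phi_v)_{v\in B}$ be a smooth family of Hamiltonian diffeomorphisms,
supported in a fixed compact set, such that
\begin{equation}\label{half}
\<\Phi_v(x),v\><0\quad\hbox{for all }v\in\partial B,\ x\in Q .
\end{equation}
Then $I_\gamma(\Phi_v(Q))\geq1$ for some $v\in B$.
\end{theorem}

The basic example is $\Phi_v(Q)=L-v$, with $L$ in the interior of $B$. We write
$X_v$, $S_v$, $\Sigma_{v,s}$, $m_v$ for the objects attached to $\Phi_v$.
{\em In sections 3 to 5 we assume that $I_\gamma(\Phi_v(Q))<1$ for all
$v\in B$, and we derive a contradiction.}

\section{An associated diffusion problem}

\subsection{A class of measures}

For $x\in\C^n$ let $g_\tau(x)=(2\pi\tau)^{-n/2}e^{-|x|^2/2\tau}$. The
normalization is the one of dimension $n$, not $2n$.

\begin{definition}
For $\tau>0$, $\cN_\tau$ is the set of probability measures $\nu$ on $\C^n$
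such that $\int x\,d\nu=0$, $\int|x|^2d\nu\leq n\tau$, and
$\nu*g_\epsilon\leq g_{\tau+\epsilon}$ everywhere for all $\epsilon>0$.
\end{definition}

The set $\cN_\tau$ is weakly compact, and it is the dilate of $\cN:=\cN_1$ by
$\sqrt\tau$. For a real $n$-dimensional subspace $P$, let $\Gamma_{P,\tau}$ be
the centred Gaussian measure on $P$ with covariance $\tau\,\mathrm{Id}_P$. If
$x=x'+x''\in P\oplus P^\perp$, then
\[
\Gamma_{P,\tau}*g_\epsilon(x)=g_{\tau+\epsilon}(x')\,e^{-|x''|^2/2\epsilon}
\leq g_{\tau+\epsilon}(x),
\]
so $\Gamma_{P,\tau}\in\cN_\tau$.

\begin{lemma}\label{meas}
a) If $x$ has law $\Gamma_{P,\tau}$ and, given $x$, the law of $x'$ lies in
$\cN$, then the law of $x+x'$ lies in $\cN_{1+\tau}$.\\
b) Every $\nu\in\cN$ has no atoms and satisfies $\int|x|^2d\nu=n$.\\
c) On an immersed $n$-dimensional submanifold, every $\nu\in\cN$ is bounded
above by $g_1\cH^n$, where $\cH^n$ is the Hausdorff measure.
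\end{lemma}
{\em Proof.} a) Means and second moments add. The convolution of the law of
$x+x'$ with $g_\epsilon$ is at most
$\Gamma_{P,\tau}*g_{1+\epsilon}\leq g_{1+\tau+\epsilon}$.

b) An atom would make $\nu*g_\epsilon$ unbounded as $\epsilon\to0$. By Jensen's
inequality, $\nu*g_\epsilon(0)\leq g_{1+\epsilon}(0)$ implies
$\int|x|^2d\nu\geq n\epsilon\log(1+1/\epsilon)$. Let $\epsilon\to\infty$.

c) Let $O$ be an open subset of finite volume of an embedded piece. For
$x\in O$ we have $\liminf_{\epsilon\to0}\int_Og_\epsilon(z-x)\,d\cH^n(z)\geq1$.
Fatou's lemma gives
$\nu(O)\leq\liminf\int_O\nu*g_\epsilon\,d\cH^n\leq\int_Og_1\,d\cH^n$. We
conclude by outer regularity, using countably many embedded pieces. \bbox

\subsection{Choosing the time parameter}

Consider the gauge of a slice,
\[
\ell_{v,s}(z)=\inf\{\lambda\geq0:\ z\in\lambda\Sigma_{v,s}\}\in[0,\infty].
\]
It is positively homogeneous of degree one in $z$, and lower semicontinuous in
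$(v,s,z)$. It satisfies $\ell_{v,s}(z)\geq|z|/r_*$, where $r_*$ is the maximum
of all the $|X_v|$. We call $R>0$ {\em admissible} for $(v,s)$ if
\begin{equation}\label{adm}
R^2\int\ell_{v,s}(y+x)^2\,d\nu(x)+2|y|^2>n
\quad\hbox{for all }y\in\C^n,\ \nu\in\cN .
\end{equation}
The left hand side is lower semicontinuous in all its variables, and only a
compact set of pairs $(y,\nu)$ matters. So admissibility is an open condition on
$(v,s,R)$. By Lemma~\ref{meas} b), every $R>r_*$ is admissible.

\begin{lemma}\label{slice}
If $s$ is a regular value of $S_v$ and $R^\gamma>m_v(s)$, then $R$ is
admissible.
\end{lemma}
{\em Proof.} Write $\ell=\ell_{v,s}$ and let $\mu$ be the translate of $\nu$ by
$y$. We may assume $\int\ell^2d\mu<\infty$. Then $\mu$ is carried by the
immersed cone $\mathcal C=\{\lambda x:\lambda>0,\ x\in\Sigma_{v,s}\}$. Put
$\kappa=\gamma/n\in[1/3,1]$ and
\[
w(z)=\tfrac12\kappa R^2\ell(z)^2+\tfrac12(1-\kappa)|z|^2 .
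\]
A point of $\mathcal C$ can be written $z=\ell(z)x$ with $x\in\Sigma_{v,s}$.
The inequality of arithmetic and geometric means then gives
$w(z)\geq\frac12|z|^2(R/|x|)^{2\kappa}$. By the area formula,
\[
\int_{\mathcal C}e^{-w}d\cH^n\leq\int_{S_v^{-1}(s)}\int_0^\infty
e^{-\frac12r^2(R/|X_v|)^{2\kappa}}r^{n-1}dr\,d\varsigma
=(2\pi)^{n/2}\frac{m_v(s)}{R^\gamma}<(2\pi)^{n/2}.
\]
Lemma~\ref{meas} c) now yields $\int e^{\frac12|z-y|^2-w(z)}d\mu(z)<1$. So
$\int w\,d\mu>n/2$ by Jensen's inequality. Since $\int|z|^2d\mu=n+|y|^2$, this
reads
\[
R^2\int\ell^2d\mu+\frac{1-\kappa}{\kappa}|y|^2>n ,
\]
and $(1-\kappa)/\kappa\leq2$. \bbox

Let $\rho(v,s)$ be the infimum of the admissible numbers. It is bounded, upper
semicontinuous and $\pi/2$-periodic in $s$, and every $R>\rho(v,s)$ is
admissible. By Lemma~\ref{slice}, Sard's theorem and our assumption, the mean
value of $\rho(v,.)^\gamma$ is less than $1$ for each $v$.

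Fix $v$. Approximating from above, we find a smooth periodic function
$R>\rho(v,.)$ such that $R^\gamma$ has mean less than $1$. By Jensen's
inequality $R^{-2}$ has mean greater than $1$. The inequality $R>\rho$ persists
for nearby $v$. We glue the functions $R^{-2}$ by a partition of unity on $B$
and divide the result by its mean. This gives a smooth function
$R(v,s)>\rho(v,s)$ such that $R(v,.)^{-2}$ has mean exactly $1$. Let $s_v(t)$
solve
\[
s_v'=\tfrac12R(v,s_v)^2,\qquad s_v(0)=0 .
\]
Since $\int_0^{\pi/2}2R^{-2}ds=\pi$, we have obtained the following.

\begin{proposition}\label{time}
There is a smooth function $s_v(t)$ on $B\times\R$, with $s_v'>0$ and
$s_v(t+\pi)=s_v(t)+\pi/2$, such that $H_{v,t}:=s_v'(t)\,\ell_{v,s_v(t)}^2$
satisfies
\begin{equation}\label{Hbig}
\int H_{v,t}(y+x)\,d\nu(x)+|y|^2>n/2\quad\hbox{for all }y\in\C^n,\ \nu\in\cN .
\end{equation}
\end{proposition}

\subsection{The ambient Hamiltonian}

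We write $u_+=\max(u,0)$, and $\tr_P$ for the trace of the restriction of a
quadratic form to a subspace $P$.

\begin{proposition}\label{barrier}
There are constants $\delta\in(0,1)$ and $C_0$, a continuous map
$v\mapsto b_v\in\C^n$ with $b_v=2v/|v|$ on $\partial B$, and continuous
functions $G_{v,t}(y)$, $\Psi_{v,t}(y)$ on $B\times(\R/\pi\Z)\times\C^n$ such
that:
\begin{itemize}
\item[a)] $G_{v,t}$ is nonnegative and positively homogeneous of degree two,
and $G_{v,t}<s_v'(t)$ on $\Sigma_{v,s_v(t)}$;
\item[b)] $\Psi_{v,t}$ is smooth, $|\Psi-G|\leq C_0$ and $\|D^2\Psi\|\leq C_0$;
\item[c)] $\Psi-\frac12\<y,\nabla\Psi\>\leq\frac12(\tr_PD^2\Psi-n)$ for every
real $n$-plane $P$;
\item[d)] $\Psi_{v,t}(y)\geq2\delta-(1-\delta)|y|^2+\<y,b_v\>_+^2$.
\end{itemize}
\end{proposition}
{\em Proof.} {\bf Step 1: construction of $G$.} On
$B\times(\R/\pi\Z)\times S^{2n-1}$ the function $H$ is lower semicontinuous and
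has a positive lower bound. So it is the limit of a strictly increasing sequence
of smooth positive functions, which we extend homogeneously in $y$. For each of
them, consider the set of $(v,t,y,\nu)$ where (\ref{Hbig}) fails when that
function replaces $H$. These sets are compact and decreasing, and their
intersection is empty by monotone convergence. Hence one term $G^0$ of the
sequence satisfies (\ref{Hbig}). For small $\delta>0$ we then have
\begin{equation}\label{G0}
\int G^0_{v,t}(y+x)\,d\nu(x)\geq n/2+3\delta-(1-\delta)|y|^2 .
\end{equation}
This follows from compactness when $|y|^2\leq n$, and from $G^0\geq0$ otherwise.

By (\ref{half}) we can cut off $2v/|v|$ near $\partial B$ to get $b_v$ with
$\<X_v,b_v\>\leq0$ for all $v$. Put $G=G^0+\<y,b_v\>_+^2$. The added term
vanishes on the slices, and $\ell_{v,s}\leq1$ on $\Sigma_{v,s}$. So a) holds.
The gradient of $G_{v,t}$ is Lipschitz with a uniform constant $C_1$.

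\medskip\noindent{\bf Step 2: construction of $\Psi$.} We omit $v,t$ and set
\[
U(y)=\inf_{\nu\in\cN}\int G(y+x)\,d\nu(x).
\]
This is continuous in $(v,t,y)$, because the second moments are bounded. The
function $U-\frac12C_1|y|^2$ is an infimum of concave functions, so it is
concave. Since each $\nu$ has mean zero, $|U-G|\leq nC_1/2$. Let $N_\epsilon$ be
the centred Gaussian measure on $\C^n$ with covariance $\epsilon\,\mathrm{Id}$.
Define
\[
U_\epsilon=U*N_\epsilon,\qquad \Psi=U_\epsilon-n/2-n\epsilon C_1 .
\]
Writing $U=G+(U-G)$ gives b). For small $\epsilon$, d) follows from (\ref{G0})
and from Jensen's inequality applied to the convex function $\<.,b_v\>_+^2$.

It remains to prove c). By homogeneity, the infimum of $\int G(y+x)\,d\nu$ over
$\cN_{1+\tau}$ is $(1+\tau)U(y/\sqrt{1+\tau})$. In Lemma~\ref{meas} a), choose
the law of $x'$ to be almost optimal for $U(y+x)$. By continuity this choice can
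be made constant on the pieces of a countable Borel partition. We get
\[
(1+\tau)\,U(y/\sqrt{1+\tau})\leq U*\Gamma_{P,\tau}(y).
\]
Convolution with $N_{\epsilon(1+\tau)}$ turns this into
\[
(1+\tau)\,U_\epsilon(y/\sqrt{1+\tau})\leq
U_\epsilon*\Gamma_{P,\tau}*N_{\epsilon\tau}(y).
\]
The two sides agree at $\tau=0$. Differentiating there,
\[
U_\epsilon-\tfrac12\<y,\nabla U_\epsilon\>\leq\tfrac12\tr_PD^2U_\epsilon
+\tfrac\epsilon2\Delta U_\epsilon\leq\tfrac12\tr_PD^2U_\epsilon+n\epsilon C_1,
\]
which is c). \bbox

\section{Introducing generating functions}

\subsection{Conic families}

We use variables $Z=(q,\eta)$, where $q\in\R^n$ and
$\eta=(\lambda,\zeta)\in\R\times\R^d$. Let $\iota$ be the involution
$\iota(q,\lambda,\zeta)=(-q,\lambda,-\zeta)$.

\begin{definition}
A {\em conic family} is a function $F_t(Z)$, positively homogeneous of degree
two in $Z$, such that $F_{t+\pi}\circ\iota=F_t$, the derivatives $\partial_tF$
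and $\nabla F=\nabla_ZF$ are continuous, and $\nabla F$ is uniformly Lipschitz
in $Z$. A point $Z\neq0$ with $\partial_\eta F_t(Z)=0$ is called {\em fibre
critical}, and we attach to it the point $y=q-i\partial_qF_t(Z)$.
\end{definition}
When $F$ depends on parameters in a compact set, we ask for joint continuity and
for a uniform Lipschitz constant.

\begin{lemma}\label{gen}
Let $\psi$ be a Hamiltonian diffeomorphism and let $c(t)$ be a smooth positive
$\pi$-periodic function. There is a conic family $F$ with the following
property. At each fibre critical point we have $\lambda>0$, and there is
$x\in\R^n$ with
\begin{equation}\label{crit}
a_\psi(e^{it}x)=c(t),\quad e^{it}y=\lambda\psi(e^{it}x),\quad
-\partial_tF+\tfrac12|y|^2=\lambda^2\left(\tfrac12|x|^2+c'(t)\right).
\end{equation}
\end{lemma}
{\em Proof.} Subdividing an isotopy, write $\psi=\psi_l\circ\dots\circ\psi_1$
with factors $C^1$-close to the identity. Each $e^{-it}\psi_je^{it}$ has a
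unique compactly supported generating function $\phi_{j,t}$. This means that it
maps $(q,p)$ to $(q',p')$ if and only if
\[
q=q'+\partial_p\phi_{j,t}(q',p),\qquad p'=p+\partial_q\phi_{j,t}(q',p).
\]
By uniqueness $\phi_{j,t+\pi}(-z)=\phi_{j,t}(z)$. With $q^l=q$ and
$\zeta=(q^0,p^0,\dots,q^{l-1},p^{l-1})$, put
\[
f_t(q,\zeta)=\sum_{j=1}^l\left(p^{j-1}\cdot(q^j-q^{j-1})
+\phi_{j,t}(q^j,p^{j-1})\right).
\]
The equation $\partial_\zeta f_t=0$ says that $p^0=0$ and that the $(q^j,p^j)$
are the successive images of $x=q^0\in\R^n$. The last image is
$Y=e^{-it}\psi(e^{it}x)=q-i\partial_qf_t$. On this critical set
\begin{equation}\label{HJ}
f_t-\tfrac12q\cdot\partial_qf_t=a_\psi(e^{it}x),\qquad
-\partial_tf_t=\tfrac12|x|^2-\tfrac12|Y|^2 .
\end{equation}
Indeed, as functions of $x$, both sides of the first identity are compactly
supported primitives of $Y^*\alpha$. Differentiating it in $t$ with $x$ fixed
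gives $\partial_tf_t=\frac{d}{dt}a_\psi(e^{it}x)-\alpha(\dot Y)$. The second
identity follows, since
$\alpha(\dot Y)=-\frac12|Y|^2+\frac12|x|^2+\frac{d}{dt}a_\psi(e^{it}x)$.

We now homogenize. Let $\hat\phi_{j,t}(\lambda,z)=\lambda^2\phi_{j,t}(z/\lambda)$
for $\lambda>0$, and $\hat\phi_{j,t}=0$ for $\lambda\leq0$. For $\lambda>0$ its
gradient is $O(\lambda)$ and its Hessian is bounded. So its gradient is globally
Lipschitz. Choose $\epsilon_0>0$ such that the open ball of radius
$1/\epsilon_0$ contains all the supports. Let $\chi_0$ be a smooth function with
$\chi_0'>0$ and $\chi_0(u)=u|u|$ for $|u|\geq\epsilon_0$. Put
$\chi(\lambda,q)=|q|^2\chi_0(\lambda/|q|)$, extended by $\lambda|\lambda|$ at
$q=0$. Then $\chi$ is smooth with $\partial_\lambda\chi>0$ away from the origin.
Define the conic family
\[
F_t(Z)=\sum_{j=1}^l\left(p^{j-1}\cdot(q^j-q^{j-1})
+\hat\phi_{j,t}(\lambda,q^j,p^{j-1})\right)-c(t)\chi(\lambda,q).
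\]

Suppose that $\partial_\eta F_t(Z)=0$ and $\lambda\leq\epsilon_0|q|$. We claim
that all the $\hat\phi_{j,t}$ have zero gradient at $Z$. This is clear if
$\lambda\leq0$. If $\lambda>0$, then $(q,\zeta)/\lambda$ describes an orbit
which ends outside the ball of radius $1/\epsilon_0$. Such an orbit is constant
and misses the supports, which proves the claim. Hence
$0=\partial_\lambda F=-c\,\partial_\lambda\chi$. This forces $(\lambda,q)=0$,
and then $\zeta=0$.

So near a fibre critical point we have $\lambda>\epsilon_0|q|$ and
$F_t=\lambda^2(f_t(q/\lambda,\zeta/\lambda)-c(t))$. The equation
$\partial_\lambda F=0$ becomes $f_t-\frac12q\cdot\partial_qf_t=c(t)$ at
$(q,\zeta)/\lambda$, and $y=\lambda Y$. Now (\ref{crit}) follows from
(\ref{HJ}). \bbox

\subsection{Generating the cones over the slices}

We apply the lemma after winding a thin shell of $\R^n$ many times along $Q$.

\begin{proposition}\label{family}
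There are conic families $F_{v,t}$ ($v\in B$) and $F^u_t$ ($u\in[0,1]$), defined
on the same space, such that:
\begin{itemize}
\item[a)] $-\partial_tF_{v,t}+\frac12|y|^2>G_{v,t}(e^{it}y)$ at the fibre
critical points of $F_{v,t}$;
\item[b)] $-\partial_tF^u_t+\frac12|y|^2>0$ at the fibre critical points of
$F^u_t$;
\item[c)] $F^1_t=F_{0,t}$, the family $F^0$ does not depend on $t$, and
$F^0(0,\lambda,0)>0$ for $\lambda\neq0$.
\end{itemize}
\end{proposition}
{\em Proof.} Let $\Phi^u$ be a Hamiltonian isotopy from the identity to
$\Phi_0$. Let $a_*$ bound all the $|a_{\Phi_v}|$ and $|a_{\Phi^u}|$. Choose an
integer $j_0$, and then a number $\vartheta_0$, such that
\[
c_v(t):=s_v(t)-t/2+j_0\pi/2\quad\hbox{satisfies}\quad
a_*<c_v(t)<\vartheta_0/2-a_* .
\]
This is possible because $c_v$ is $\pi$-periodic. For $\epsilon>0$, let
$\vartheta(r)$ be smooth and nonincreasing, equal to $\vartheta_0$ for $r\leq1$
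and to $0$ for $r\geq1+\epsilon$. The twist $\cT(z)=e^{i\vartheta(|z|)}z$ is
Hamiltonian, and $\cT^*\alpha-\alpha=\frac12|z|^2d\vartheta$. Therefore
\[
\vartheta(|z|)/2\leq a_\cT(z)\leq(1+\epsilon)^2\vartheta(|z|)/2 .
\]

Let $F_{v,t}$ be given by Lemma~\ref{gen} for $\Phi_v\circ\cT$ and $c_v$. Let
$F^u_t$ be given by it for $\Phi^u\circ\cT$ and $c^u(t)=uc_0(t)+(1-u)c_0(0)$. In
both cases we factor $\cT$ into small radial twists. We factor $\Phi_v$ along
the isotopy to $\Phi_0$ followed by the segment from $0$ to $v$, and $\Phi^u$
along the isotopy to $\Phi^u$ followed by a constant path. With a fixed number
of factors, the families are continuous in the parameters and $F^1_t=F_{0,t}$.

At a fibre critical point of $F_{v,t}$, the first equation of (\ref{crit}) reads
\[
a_{\Phi_v}(\cT(e^{it}x))+a_\cT(x)=c_v(t).
\]
It implies $0<a_\cT(x)<\vartheta_0/2$, hence $1<|x|<1+\epsilon$. Put
$\theta=t+\vartheta(|x|)$ and $\xi=x/|x|$. Then, uniformly,
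\[
S_v(\theta,\xi)=s_v(t)+j_0\pi/2+O(\epsilon),\qquad
e^{it}y/\lambda=X_v(\theta,\xi)+O(\epsilon).
\]
By Proposition~\ref{barrier} a) and compactness, for small $\epsilon$ we get
\[
G_{v,t}(e^{it}y)<\lambda^2s_v'(t)\leq\lambda^2\left(\tfrac12|x|^2+c_v'(t)\right).
\]
This proves a). For $F^u$ we get $|x|>1$ in the same way, and
$\frac12+(c^u)'=\frac12(1-u)+us_0'>0$. This proves b).

Radial twists commute with $e^{it}$, so $F^0$ does not depend on $t$. They also
fix the origin. So by (\ref{HJ}), $F^0(0,\lambda,0)$ equals
$(a_\cT(0)-c^0)\lambda^2$ for $\lambda>0$, and it equals $c^0\lambda^2$ for
$\lambda<0$. Both coefficients are positive. \bbox

\section{Discrete loops}

\subsection{The action functional}

Let $N$ be an even integer, $h=\pi/N$ and $t_j=jh$. For odd $k$, consider the
spaces of sequences indexed by $j\in\Z$
\[
\cY_k=\{y_{j+kN}=-y_j\},\quad\cW_k=\{\eta_{j+kN}=\iota\eta_j\},\quad
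\cZ_k=\{Z_{j+kN}=\iota Z_j\},
\]
where $y_j=q_j-ip_j\in\C^n$. Note that $\dim\cZ_k=nkN+\dim\cW_k$. Sums run over
$0\leq j<kN$, and $\|y\|^2=h\sum|y_j|^2$, $\|\eta\|^2=h\sum|\eta_j|^2$. Define
\[
A(y)=\sum p_j\cdot(q_{j+1}-q_j)+\tfrac12\|y\|^2,\qquad
\cA_v(y)=A(y)-h\sum\Psi_{v,t_j}(e^{it_j}y_j).
\]
Thus $A$ is a discrete version of the symplectic area of the closed loop
$e^{it}y(t)$.

Let $\Lambda$ be a Lipschitz constant for all the $\nabla F_{v,t}$ and
$\nabla F^u_t$. Define $\Theta_v:\cY_k\times\cW_k\to\cZ_k$ by
\[
\Theta_v(y,\eta)_j=\nabla F_{v,t_j}(Z_j)+\Lambda(Z_{j+1}-Z_j)-(p_j,0),
\qquad Z_j=(q_j,\eta_j).
\]
Define $\Theta^u$ in the same way from $F^u$.

The group $\Z_k$ acts by $y_j\mapsto-y_{j+N}$, $\eta_j\mapsto\iota\eta_{j+N}$
and $Z_j\mapsto\iota Z_{j+N}$. The function $\cA_v$ is invariant and $\Theta_v$
is equivariant. The fixed subspaces are $\cY_1$, $\cW_1$ and $\cZ_1$. On them
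$\Theta_v$ restricts to the map for $k=1$, and $\cA_v$ to $k$ times the function
for $k=1$.

\begin{lemma}\label{pos}
There is $\mu_0>0$ such that, for all large $N$ and all $k$, $v$, $u$,
\begin{align*}
\Theta_v(y,\eta)=0\ &\Longrightarrow\
A(y)-h\sum G_{v,t_j}(e^{it_j}y_j)\geq\mu_0(\|y\|^2+\|\eta\|^2),\\
\Theta^u(y,\eta)=0\ &\Longrightarrow\ A(y)\geq\mu_0(\|y\|^2+\|\eta\|^2).
\end{align*}
\end{lemma}
{\em Proof.} We omit $v$. By Proposition~\ref{family} a), homogeneity and
compactness, there are $\mu_0>0$ and $C$ such that for all $t$, $Z$, $p$, with
$y=q-ip$,
\begin{equation}\label{coer}
-\partial_tF_t(Z)+\tfrac12|y|^2-G_t(e^{it}y)+C|\nabla F_t(Z)-(p,0)|^2
\geq2\mu_0(|y|^2+|\eta|^2).
\end{equation}
At a zero of $\Theta$, put $\Delta_j=Z_{j+1}-Z_j$. Then
\begin{align*}
p_j\cdot(q_{j+1}-q_j)&=\nabla F_{t_j}(Z_j)\cdot\Delta_j+\Lambda|\Delta_j|^2\\
&\geq F_{t_j}(Z_{j+1})-F_{t_j}(Z_j)
+\tfrac1{2\Lambda}|\nabla F_{t_j}(Z_j)-(p_j,0)|^2 .
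\end{align*}
By periodicity, the differences of $F$ add up to
\[
\sum\left(F_{t_{j-1}}(Z_j)-F_{t_j}(Z_j)\right)
=h\sum\left(-\partial_tF_{t_j}(Z_j)+o(1)|Z_j|^2\right),
\]
where $o(1)$ tends to zero uniformly as $h\to0$. For small $h$ we have
$1/(2\Lambda)\geq Ch$, and (\ref{coer}) gives the first claim. The second is
proved in the same way, with $0$ in place of $G$. \bbox

\subsection{A half-dimensional subspace}

Here $k=1$. To each polynomial $w(t)=\sum\hat w_me^{-imt}$, with $m$ odd,
$0<m<N$ and $\hat w_m\in\C^n$, we associate the sequence
\[
q_j=\mathrm{Re}\,w(t_j),\qquad p_j=-\mathrm{Im}\,w(t_j+h/2).
\]
These sequences form a subspace $E\subset\cY_1$. Put
$\bar y=\frac1N\sum e^{it_j}y_j$. The orthogonality of the exponentials gives
\[
\|y\|^2=\pi\sum_m|\hat w_m|^2,\quad
A(y)=\sum_m\left(\frac\pi2-N\sin\frac{m\pi}{2N}\right)|\hat w_m|^2,\quad
\bar y=\frac{1+e^{-ih/2}}2\,\hat w_1 .
\]
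In particular $\dim E=nN$ and $|\hat w_1|\leq2|\bar y|$. The coefficient in $A$
is $O(h^2)$ for $m=1$, and it is at most $-\pi+O(h^2)$ for $m\geq3$. Hence for
large $N$ and all $y\in E$,
\begin{equation}\label{wirt}
A(y)\leq\tfrac12\mu_0\|y\|^2,\qquad
A(y)\leq4\pi|\bar y|^2-(1-\delta)\|y\|^2 .
\end{equation}
We combine the second inequality with Proposition~\ref{barrier} d) and Jensen's
inequality:
\[
\cA_v(y)\leq-2\pi\delta+4\pi|\bar y|^2-\pi\<\bar y,b_v\>_+^2 .
\]
Now we let the vertex depend on the loop. If $r_B$ is the radius of $B$, put
\[
\mathbf v(y)=\frac{r_B\,\bar y}{\max(|\bar y|,\sqrt\delta/2)}\in B .
\]
Either $4|\bar y|^2\leq\delta$, or $\mathbf v(y)\in\partial B$ and
$\<\bar y,b_{\mathbf v(y)}\>=2|\bar y|$. In both cases
\begin{equation}\label{neg}
\cA_{\mathbf v(y)}(y)\leq-\pi\delta\quad\hbox{for all }y\in E .
\end{equation}

\begin{lemma}\label{degree}
For large $N$, the map $(y,\eta)\mapsto\Theta_{\mathbf v(y)}(y,\eta)$ from
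$E\times\cW_1$ to $\cZ_1$ vanishes only at the origin, and its local degree
there is odd.
\end{lemma}
{\em Proof.} The two spaces have the same dimension. By Lemma~\ref{pos},
$G\geq0$ and the first inequality of (\ref{wirt}), none of the maps $\Theta_v$,
$\Theta^u$ has a zero in $E\times\cW_1$ other than the origin. We contract
$\mathbf v$ to $0$ and then let $u$ go from $1$ to $0$. This shows that the
degree is that of $\Theta^0$.

Since $F^0$ is independent of $t$, it is invariant under $\iota$. So
$\Theta^0(-y,\iota\eta)=\iota\Theta^0(y,\eta)$. In the source and in the target,
the fixed subspace of the involution is the space $\R^N$ of periodic sequences
$(\lambda_j)$. For an equivariant map between isomorphic representations of
$\Z_2$, the local degree is congruent modulo $2$ to that of its restriction to
the fixed subspaces (see \cite{tD}). Here this restriction is
\[
(\lambda_j)\longmapsto\big(\varphi(\lambda_j)+\Lambda(\lambda_{j+1}-\lambda_j)\big),
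\qquad\varphi(\lambda)=\partial_\lambda F^0(0,\lambda,0).
\]
By Proposition~\ref{family} c), $\varphi$ is linear on each half-line, with
slopes in $(0,\Lambda]$. For any such slopes a zero satisfies
$|\lambda_{j+1}|\leq\varkappa|\lambda_j|$ with $\varkappa<1$, so it is trivial by
periodicity. We may therefore deform both slopes to $\Lambda$. The map becomes a
linear isomorphism, and its degree is $\pm1$. \bbox

\subsection{The Morse index}

The relation between the index of a discrete action and the Maslov index is
classical \cite{Ar,RS}. We include the argument for the estimate that we need.

\begin{lemma}\label{index}
For all large $N$ and $k$ the following holds. If $v\in B$ and $y\in\cY_k$
satisfy $\cA_v(y)-\frac12d\cA_v(y)y\leq-\delta k/2$, then the Hessian of $\cA_v$
at $y$ has more than $nkN$ negative eigenvalues.
\end{lemma}
{\em Proof.} Let $J=kN$. Let $M_j$ be the Hessian at $y_j$ of the function
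$z\mapsto\Psi_{v,t_j}(e^{it_j}z)-\frac12|z|^2$. The hypothesis and
Proposition~\ref{barrier} c) give
\begin{equation}\label{trace}
h\sum\tr_{P_j}M_j\geq\delta k\quad\hbox{for any $n$-planes }P_j .
\end{equation}

For any sequence $M=(M_j)$ of symmetric maps of norm at most $C_0+2$, consider
the quadratic form
\[
\sum\big(p_j\cdot(q_{j+1}-q_j)-hK_j(q_j,p_j)\big),\qquad
K_j(z)=\tfrac12\<M_jz,z\>,
\]
on the subspace $q_0=q_J=0$. Let $\mathrm{ind}(M)$ be its index. The equations
\[
q_{j+1}=q_j+h\partial_pK_j(q_j,p_j),\qquad p_{j-1}=p_j+h\partial_qK_j(q_j,p_j)
\]
define linear symplectic maps $T_j:(q_j,p_{j-1})\mapsto(q_{j+1},p_j)$, with
$T_j=1+h\,iM_j+O(h^2)$. Put $P_0=\{q=0\}$ and $P_{j+1}=T_jP_j$. The kernel of the
form is isomorphic to $P_J\cap P_0$.

A Lagrangian plane $gP_0$, with $g\in U(n)$, has the angle $\arg\det g$, defined
modulo $\pi$. From $P_j$ to $P_{j+1}$ this angle increases by
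$h\,\tr_{P_j}M_j+O(h^2)$. The sum $\beta(M)$ of these increments is a
determination of the angle of $P_J$ which is continuous in $M$, and
$\beta(0)=0$.

Let $M$ move along a segment from $M'$ to $M''$, where all the $M_j''-M_j'$ are
positive definite. The quadratic form decreases strictly, so the index increases
by the sum of the dimensions of the kernels met before the end point. Each $T_j$
moves along the flow of a positive definite Hamiltonian, and so does their
product. Hence, if $P_J=gP_0$, the $n$ eigenvalues of the unitary matrix $gg^T$
turn strictly counterclockwise. Their total rotation is
$2(\beta(M'')-\beta(M'))$, and $\dim P_J\cap P_0$ is the multiplicity of the
eigenvalue $1$. Therefore
\[
\left|\,\mathrm{ind}(M'')-\mathrm{ind}(M')-\frac{\beta(M'')-\beta(M')}\pi\,\right|
\leq n .
\]
We apply this twice with $M'_j=-(C_0+2)\mathrm{Id}$, taking for $M''$ first our
Hessians and then $0$. Since $\mathrm{ind}(0)=n(J-1)$, (\ref{trace}) yields
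\[
\mathrm{ind}(M)\geq nJ-3n+\frac{\beta(M)}\pi\geq nJ-3n+\frac{(\delta-Ch)k}\pi ,
\]
where $C$ depends only on $n$ and $C_0$. This exceeds $nJ$ when
$Ch\leq\delta/2$ and $k>6\pi n/\delta$. \bbox

\subsection{Proof of Theorem~\ref{key}}

Fix $N$ large enough for all of the above. Then fix a prime $k$, large enough
for Lemma~\ref{index} and larger than the absolute value of the degree in
Lemma~\ref{degree}. We use sheaf cohomology with compact supports and
coefficients in $\Z_k$. We write $H^*_{c,\Z_k}$ for its Borel equivariant
version, the reduced Borel cohomology of the one-point compactification. Put
$D=\dim\cZ_k$.

\paragraph{Step 1: a cohomology class.}
Let $C_2=\pi C_0+1$ and $\varrho=C_2k/\mu_0$. Choose $\epsilon>0$ with
$\epsilon\varrho^2<k$, and put $\tilde\cA_v=\cA_v-\epsilon\|y\|^4$. This
function tends to $-\infty$ at infinity. Consider the locally compact
$\Z_k$-space
\[
\Omega=\{(v,y,\eta)\in B\times\cY_k\times\cW_k:\
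-C_2k<\tilde\cA_v(y)\leq-\delta k\}.
\]
By Lemma~\ref{pos} and $|\Psi-G|\leq C_0$, a zero of $\Theta$ with
$\|y\|^2\leq\varrho$ satisfies
\[
\tilde\cA_v(y)>\mu_0(\|y\|^2+\|\eta\|^2)-C_2k .
\]
In particular $\tilde\cA_v(y)>0$ if $\|y\|^2=\varrho$. So the set
\[
\mathcal K=\{(v,y,\eta):\ \Theta_v(y,\eta)=0,\ \|y\|^2\leq\varrho,\
\tilde\cA_v(y)\leq-\delta k\}
\]
is compact, and it is the whole zero set of $\Theta$ in the open subset
$\Omega\cap\{\|y\|^2<\varrho\}$ of $\Omega$. The representation $\cZ_k$ is
oriented because $k$ is odd. We pull back its equivariant Thom class by $\Theta$
to that open subset, and extend by zero. This defines a class
\[
\mathfrak e\in H^D_{c,\Z_k}(\Omega),
\]
supported on $\mathcal K$.

\paragraph{Step 2: the class vanishes.}
Fix $v$. At a critical point of $\tilde\cA_v$ we have
\[
\cA_v(y)-\tfrac12d\cA_v(y)y=\tilde\cA_v(y)-\epsilon\|y\|^4\leq\tilde\cA_v(y),
\]
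and the Hessian of $\tilde\cA_v$ is at most that of $\cA_v$. By
Lemma~\ref{index}, the critical points below the level $-\delta k/2$ have index
greater than $nkN$.

Let $a<b<-\delta k/2$ be regular values. After a $C^2$-small perturbation to a
Morse function, the compact cobordism $\{a\leq\tilde\cA_v\leq b\}$ is built from
handles of index greater than $nkN$. Hence
\[
H^j_c(\{a<\tilde\cA_v\leq b\})=0\quad\hbox{for }j\leq nkN .
\]
The same holds when $a$ and $b$ are not regular: approximate them from above by
regular values and pass to the direct limit. After multiplying by $\cW_k$, we
see that the fibres of $\Omega\to B$ have $H^j_c=0$ for $j\leq D$. The Leray
spectral sequence with compact supports gives $H^j_c(\Omega)=0$ for $j\leq D$.
The spectral sequence of the Borel construction then gives
$H^D_{c,\Z_k}(\Omega)=0$. Thus $\mathfrak e=0$.

\paragraph{Step 3: the class does not vanish.}
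Let $O\subset E\times\cW_1$ be the open set where
$\tilde\cA_{\mathbf v(y)}(y)>-C_2k$. It contains the origin. By (\ref{neg}), the
map $(y,\eta)\mapsto(\mathbf v(y),y,\eta)$ embeds $O$ as a closed subset of the
fixed point set of $\Omega$. By Lemma~\ref{degree}, $O$ meets $\mathcal K$
exactly at the origin.

On $O$ the map $\Theta$ takes values in $\cZ_1$. The Thom class of $\cZ_k$
restricts on $\cZ_1$ to the Thom class of $\cZ_1$ times the Euler class of
$\cZ_k/\cZ_1$. This quotient is a sum of nontrivial planar representations. So
its Euler class is a nonzero multiple of a power of the generator of
$H^2(B\Z_k)$, and it is nonzero. Now restrict $\mathfrak e$ to $O$ and extend by
zero to $E\times\cW_1$. The result is the product of this Euler class, the degree
of Lemma~\ref{degree}, and a generator of $H^*_c(E\times\cW_1)$. By the choice of
$k$ it is nonzero.

Steps 2 and 3 contradict each other, and Theorem~\ref{key} is proved. \bbox

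\section{Lie spheres are volume minimizing}

\subsection{Flat and hyperbolic space}

For $c\in\{0,1\}$ we endow $(\C^n,\omega)$ with the K\"ahler metric
\[
\mathbf g_c=\frac{dr^2}{1+cr^2}+r^2\mathbf g_{S^{2n-1}}+4c\,\alpha^2,\qquad r=|y|.
\]
It is the Euclidean metric for $c=0$. For $c=1$ it is the metric of $\C H^n$
with holomorphic sectional curvature $-4$, and $r$ is the hyperbolic sine of the
distance to the origin. We denote the volume by $\vol_c$. The norm of $\alpha$
is $|\alpha|=r/(2\sqrt{1+cr^2})$.

\begin{theorem}\label{main}
Let $r_0>0$. Assume either that $n\geq3$ and $c\in\{0,1\}$, or that $n=2$, $c=1$
and $r_0^2\geq2$. Then every $L$ which is Hamiltonian isotopic to $r_0Q$
satisfies
\[
\vol_c(L)\geq\vol_c(r_0Q)=\pi\sigma r_0^n\sqrt{1+cr_0^2}.
\]
Equality holds if and only if $L$ is the image of $r_0Q$ by a holomorphic
isometry.
\end{theorem}
{\em Proof.} {\bf Step 1: the inequality.} The hypotheses ensure that
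\[
\gamma=n-2+\frac{cr_0^2}{1+cr_0^2}\in[n/3,n].
\]
The function $\log(r^{n-2}\sqrt{1+cr^2})$ is convex in $\log r$, with slope
$\gamma$ at $r_0$. Therefore
\begin{equation}\label{tangent}
r^{n-2}\sqrt{1+cr^2}\geq r_0^{n-2}\sqrt{1+cr_0^2}\ (r/r_0)^\gamma .
\end{equation}

Write $L=\Phi(r_0Q)$, and let $B$ be a ball centred at $0$ containing $L$ in its
interior. For $v\in B$ let $\tau_v$ be the transvection along the geodesic from
$v$ to $0$ which takes $v$ to $0$. For $c=0$ it is the translation by $-v$. It is
the time one map of a Hamiltonian Killing field depending smoothly on $v$. We cut
off its Hamiltonian far away, without changing $\tau_v$ on $B$.

If $v\in\partial B$, then $\tau_v(B)$ is a geodesic ball with centre $-v$ and
with $0$ on its boundary. This ball is convex, and the geodesics through $0$ are
straight lines. So its interior lies in $\{\<.,v\><0\}$. Hence
Theorem~\ref{key} applies to $\Phi_v(x)=r_0^{-1}\tau_v(\Phi(r_0x))$.

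We replace $L$ by $\tau_v(L)$, for the point $v$ given by that theorem. Let $S$
now denote the primitive of $\alpha$ on the cover of $L$; its period is
$\pi r_0^2/2$. After rescaling, the conclusion of Theorem~\ref{key} is
\[
\int_0^{\pi r_0^2/2}\int_{S=s}(r/r_0)^\gamma\,d\varsigma\,ds\geq
\frac{\pi r_0^2}2\,\sigma .
\]
The norm $|dS|$, taken on $L$, is at most $|\alpha|$. The volume element of a
slice is at least $r^{n-1}d\varsigma$. So the coarea formula and (\ref{tangent})
give
\begin{align}
\vol_c(L)\geq\int_L\frac{|dS|}{|\alpha|}\,d\vol_c
&\geq2\int_0^{\pi r_0^2/2}\int_{S=s}r^{n-2}\sqrt{1+cr^2}\,d\varsigma\,ds
\label{coarea}\\
&\geq\pi\sigma r_0^n\sqrt{1+cr_0^2}.\nonumber
\end{align}

\noindent{\bf Step 2: the case of equality.} Equality in the first inequality of
(\ref{coarea}) means that the vector dual to $\alpha$, which is a multiple of
$ix$, is tangent to $L$. As $L$ is Lagrangian, $x$ is then normal to $L$. So $L$
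lies in a sphere $|x|=r$ and is invariant under $e^{it}$.

From now on we use the Euclidean metric. Let $\beta$ be the Lagrangian angle of
$L$, so that the mean curvature vector is $i\nabla\beta$. The forms $d\beta$ and
$2n\alpha/r_0^2$ agree on $r_0Q$. Their periods are preserved by Hamiltonian
isotopies, so $u=\beta-2nS/r_0^2$ is a function on $L$. Along the orbits of
$e^{it}$ its derivative is the constant $n-nr^2/r_0^2$. Hence $r=r_0$, and $u$ is
invariant under $e^{it}$.

Extend $u$ to a compactly supported Hamiltonian which is invariant under
$e^{it}$. Its flow moves $L$ through invariant submanifolds of the same sphere.
On these, $\vol_c=\sqrt{1+cr_0^2}\,\vol_0$. Since $L$ is a minimizer, the first
variation formula gives $\int_L\<\nabla\beta,\nabla u\>=0$. But
$\nabla S=ix/2$ is orthogonal to $\nabla u$, so this integral is
$\int_L|\nabla u|^2$. Thus $u$ is constant, and $L$ has mean curvature vector
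$-nx/r_0^2$.

The flow $e^{it}$ identifies the cover of $L$ with the Riemannian product of a
line and $\Sigma=\{S=0\}$. It follows that $\Delta_\Sigma x=-(n-1)x/r_0^2$, so
$\Sigma$ is minimally immersed in the sphere. Moreover
$\vol_0(L)=\pi r_0\vol_0(\Sigma)$, so $\vol_0(\Sigma)=\sigma r_0^{n-1}$. The cone
over $\Sigma$ is therefore a minimal cone of density one. By the monotonicity
formula it is an $n$-plane $P$. This plane is Lagrangian because $\alpha$
vanishes on $\Sigma$. Hence $L=\bigcup_te^{it}\{x\in P:|x|=r_0\}$ is a unitary
image of $r_0Q$. \bbox

\begin{remark}\label{two} \em
For the Clifford torus of $\C^2$ the exponent would be $\gamma=0$, which is
outside the range of Theorem~\ref{key}. The bound $\gamma\geq n/3$ comes from
matching the coefficient $(1-\kappa)/\kappa$ in Lemma~\ref{slice} with the mode
$m=3$ in (\ref{wirt}). So we make no claim about Oh's conjecture for product
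tori in $\C^n$.
\end{remark}

\subsection{The isoperimetric inequality}

For $n\geq3$ we have $H_1(Q;\Z)=\Z$. Let $L_u$ be an isotopy of embedded
Lagrangian submanifolds of $\C^n$ with $L_0=Q$. The period $a(L_u)$ of $\alpha$
on the generator never vanishes, since $\C^n$ contains no closed exact Lagrangian
submanifold \cite{Gr}. The dilates $(\pi/2a(L_u))^{1/2}L_u$ have constant period.
So they form an exact Lagrangian isotopy, which extends to an ambient Hamiltonian
isotopy. Theorem~\ref{main} then takes the following scale invariant form.

\begin{corollary}\label{iso}
Let $n\geq3$ and let $L\subset\C^n$ be Lagrangian isotopic to the Lie sphere.
Then $L$ satisfies (\ref{isop}). Equality holds if and only if $L$ is obtained
from $Q$ by a dilation, a unitary map and a translation.
\end{corollary}

\end{document}
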